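\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\hP}{\widehat P}
\newcommand{\hE}{\widehat E}

\title[Asymptotic direction and condition $(T')$]
{Asymptotic direction and condition $(T')$ without uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random walks in i.i.d.\ environments that need not be uniformly
elliptic. In any dimension, and with no ellipticity at all, transience in a
single direction produces an asymptotic direction. In dimension two we prove
that a strictly elliptic walk which is transient in one direction satisfies
Sznitman's condition $(T')$, with no moment assumption on the transition
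probabilities. This answers a question of Simenhaus in the plane. The main step
is a quenched Brownian approximation valid for all starting points of a box
at once.
\bigskip

\noindent\textsc{R\'esum\'e:}
Pour une marche al\'eatoire en milieu i.i.d., la transience dans une seule
direction entra\^{\i}ne l'existence d'une direction asymptotique. En dimension
deux, sous la seule hypoth\`ese d'ellipticit\'e stricte, elle entra\^{\i}ne la
condition $(T')$ de Sznitman.
\end{abstract}

\maketitle

\section{Introduction and results}

We ask what transience in one direction implies for the trajectory of a random
walk in a random environment when the transition probabilities can be
arbitrarily small. Let $\mu$ be a law on probability vectors indexed by the $2d$
unit vectors of $\Z^d$, and let $\omega=(\omega_x)_{x\in\Z^d}$ have law
$\PP=\mu^{\otimes\Z^d}$. Under the quenched law $P_{x,\omega}$, the walk $(X_t)$
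starts at $x$ and jumps from $z$ to $z+e$ with probability $\omega_z(e)$. The
annealed law is $P_x=\int P_{x,\omega}\,d\PP$. The environment is \emph{strictly
elliptic} if $\min_e\omega_0(e)>0$ a.s., and \emph{uniformly elliptic} if this
minimum is a.s.\ bounded below by a positive constant. For
$\ell\in\R^d\setminus\{0\}$ and $\nu\in S^{d-1}$, put
\[
A_\ell=\{X_t\cdot\ell\to+\infty\},\qquad
B_\nu=\{|X_t|\to\infty,\ X_t/|X_t|\to\nu\}.
\]
Under strict ellipticity, the requirement $|X_t|\to\infty$ is redundant.

Simenhaus \cite[Theorem 1]{Si} proved that a strictly elliptic walk has a
deterministic asymptotic direction if and only if it satisfies his assumption
$(H)$: $P_0(A_\ell)=1$ for all $\ell$ in a nonempty open set. Our first result
needs only one direction, and no ellipticity.

\begin{theorem}\label{th:dir}
Let $d\ge1$ and let $\mu$ be arbitrary. If $P_0(A_\ell)>0$, there is a
deterministic $\nu\in S^{d-1}$ with $\nu\cdot\ell>0$ such that $A_\ell=B_\nu$
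$P_0$-a.s. Consequently the following are equivalent.
\begin{itemize}
\item[i)] $P_0(A_\ell)=1$ for some $\ell$.
\item[ii)] $P_0(B_\nu)=1$ for some $\nu$.
\item[iii)] For some $\nu$, $P_0(A_\ell)=1$ if $\ell\cdot\nu>0$, and
$P_0(A_\ell)=0$ otherwise.
\end{itemize}
\end{theorem}

Sznitman's condition $(T)_\gamma$ relative to $\ell$ \cite{Sz} is a quantitative
form of $(H)$. It requires that, for all $\ell'$ near $\ell$ and all $a>0$,
\[
\limsup_{L\to\infty}L^{-\gamma}\log
P_0\big(X\text{ reaches }\{x\cdot\ell'\le-aL\}\text{ before }
\{x\cdot\ell'\ge L\}\big)<0 .
\]
Condition $(T')$ is $(T)_\gamma$ for every $\gamma\in(0,1)$. Simenhaus asked
whether $(H)$ is strictly weaker than $(T)_\gamma$. Our main result shows that in
the plane it is not.

\begin{theorem}\label{th:T}
Let $d=2$ and let $\mu$ be strictly elliptic. Assume that $P_0(A_{\ell_0})>0$ for
some $\ell_0$. Then $P_0(B_\nu)=1$ for some $\nu$, and for every $\ell$ with
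$\ell\cdot\nu>0$ and every $\gamma\in(0,1)$,
\[
P_0\Big(\inf_{t\ge0}X_t\cdot\ell\le-L\Big)\le\exp(-L^\gamma)
\qquad\text{for all large }L.
\]
In particular, $(T')$ holds relative to every such $\ell$.
\end{theorem}

When $\mu$ is the Dirichlet law with positive parameters $(\alpha_e)$, Sabot and
Tournier \cite[Theorem 1]{ST} showed that $\alpha_e>\alpha_{-e}$ implies
$P_0(A_e)>0$. This gives the following consequence.

\begin{corollary}
A planar Dirichlet environment with $\alpha_e\ne\alpha_{-e}$ for some $e$
satisfies $(T')$.
\end{corollary}

Let us compare these statements with earlier work. Drewitz and Ram\'{\i}rez
\cite{DR} replaced the open set in $(H)$ by $d$ linearly independent directions
and allowed two opposite asymptotic directions. Under strict ellipticity,
$P_0(A_\ell)\in\{0,1\}$ for every $\ell$. This is due to Zerner and Merkl
\cite[Theorem 1]{ZM} for $d=2$, the only case we use, and to the recent preprint
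\cite{O2} for $d\ge3$.

For \emph{uniformly} elliptic walks in $d\ge2$, the preprint \cite{O1} proves that
$P_0(A_\ell)=1$ implies a nonzero velocity. Condition $(T)_1$ is deduced from this
in \cite[Corollary 5]{LG}, with the help of \cite{BDR,GR}. The first step of
\cite{O1} is Theorem \ref{th:dir} for uniformly elliptic, almost surely transient
walks. Ellipticity enters that step only through finitely many prescribed moves,
so Theorem \ref{th:dir} is a modest extension of it. Our proof has the same
ingredients: a truncated mean, the maximal inequality, and records of a tilted
linear form.

Theorem \ref{th:T} requires another approach. The central estimate of \cite{O1}
gives the quenched probability of crossing a slab a very light lower tail. Under
strict ellipticity this can fail because of the starting site alone, and the
velocity of a transient walk can vanish \cite{ST}. In that setting Campos and
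Ram\'{\i}rez \cite{CR} obtained $(T')$ from two hypotheses: polynomial decay of
high degree for the exit probabilities, and a negative moment for the transition
probabilities. In the plane, Theorem \ref{th:T} replaces the first by transience
and removes the second. Transience can therefore also replace the polynomial
condition in the planar case of the ballisticity criteria of \cite{CR,BRS}.
Under uniform ellipticity $(T')$ implies ballisticity \cite{Sz}, so we also get a
short proof of the planar case of \cite{O1}.

The natural full statement would be $(T)_1$ for all strictly elliptic,
directionally transient walks in every dimension $d\ge2$. We do not prove it:
neither the endpoint $\gamma=1$ nor the case $d\ge3$ is settled here. Planarity is
essential in Lemma \ref{lem:barrier} and Proposition \ref{pr:uniform}.

The proof of Theorem \ref{th:T} goes as follows. A walk that moves far sideways
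must cross typical trajectories, which then carry it forward. This use of
crossings comes from \cite{ZM}. It shows that the lateral displacement is in the
Gaussian domain of attraction. Two walks in the same environment are then shown
to be asymptotically independent. This is the second moment method of
\cite{BS,BZ}; a version of it along selected scales is used in \cite{O1}. The
maximum principle and planarity extend the resulting quenched approximation to
all starting points. Finally we run a renormalization based on comparison with a
birth and death chain, as in \cite{Sz,BDR}, in which a percolation estimate takes
the place of uniform ellipticity.

We close this section with some conventions. The sup norm is $\|\cdot\|$ and the
time shift is $\theta$. Constants $c,C$ depend only on $\mu$ and the direction,
unless stated otherwise. The annealed probability of a finite path is a product
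over the sites from which the path departs. We use two consequences freely. If a
linear form attains a strict record at a stopping time, then the continuation of
the walk, until it leaves the closed half-space ahead, is an independent copy of
the walk. Also, two walks in the same environment follow two given disjoint paths
with the same probability as two independent annealed walks.

\section{Proofs}

\subsection*{Proof of Theorem \ref{th:dir}}
Assume $P_0(A_\ell)>0$ and $\|\ell\|=1$, and call $h(x)=x\cdot\ell$ the
\emph{height}. A step changes the height by at most $1$. Let
\[
D=\inf\{t\ge1:h(X_t)\le h(X_0)\},\qquad p=P_0(D=\infty),
\]
and define ladder times by $S_0=0$ and
$S_{k+1}=\inf\{t:h(X_t)\ge h(X_{S_k})+1\}$. These are strict records of $h$. The
\emph{renewal times} $\tau_1<\tau_2<\cdots$ are the finite $S_k$, $k\ge1$, for which
$D\circ\theta_{S_k}=\infty$. Put $\tau_0=0$. The path between $\tau_{m-1}$ and
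$\tau_m$, translated to start at $0$, is the $m$-th \emph{piece}. Its final height
is denoted by $W_m\ge1$. The first lemma is the renewal structure of \cite{SZ},
together with an argument of Zerner (see \cite[Lemma 2]{Si}).

\begin{lemma}\label{lem:renewal}
We have $p>0$. Under $\hP=P_0(\,\cdot\mid D=\infty)$ all $\tau_m$ are finite, the
pieces are i.i.d., and $\hE W_1<\infty$. Under $P_0(\,\cdot\mid A_\ell)$, $\tau_1$ is
finite and the translated path after $\tau_1$ has law $\hP$.
\end{lemma}

\begin{proof}
On $A_\ell$ there is a last time at which the height is minimal. The quenched
Markov property and translation invariance give $p>0$.

Let $E$ be the event that all $S_k$ are finite, so that $A_\ell\subset E$. Given the
past at a finite $S_k$, the event $E^c$ has probability at least
$P_0(D=\infty,E^c)$. As $P_0(E)>0$, L\'evy's zero-one law forces
$P_0(D=\infty,E^c)=0$. Each finite $S_k$, $k\ge 1$, is a renewal time with conditional
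probability $p$. By the same law there are a.s.\ infinitely many renewal times on
$E$, and so $E=A_\ell$ a.s.

The event $\{\tau_1=S_k<\infty\}$ is the intersection of $\{D\circ\theta_{S_k}=\infty\}$
with an event determined by the path up to $S_k$. The same holds after
intersecting with $\{D=\infty\}$. This gives the statements on laws. Let $N$ be the
number of ladder steps in a piece, so that $W_1\le2N$. If $\hE N=\infty$, the set of
$k$ for which $S_k$ is a renewal time has density zero a.s. This is impossible,
since each $k\ge1$ belongs to it with probability at least $pP_0(A_\ell)$.
\end{proof}

Write $W=W_1$ and $b=2\hE W+1$. For a seminorm $\psi$, let
$R_\psi=\max_{t\le\tau_1}\psi(X_t)$ and
\[
\Theta_\psi(n,y)=P_0\big(X\text{ reaches }\{\psi>y\}\text{ without leaving }
\{0\le h\le n\}\big).
\]
The next lemma turns a bound for a slab into a bound for one piece.

\begin{lemma}\label{lem:transfer}
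If $n\ge1$ is an integer and $\Theta_\psi(bn,y)\le p/4$, then
\[
\hP(W\le n,\ R_\psi>2y)\le\frac{4}{pn}\,\Theta_\psi(bn,y).
\]
\end{lemma}

\begin{proof}
Call a piece wide if $W\le n$ and $R_\psi>2y$, and let $w$ be the probability of
this. Let $\vartheta$ be the $\hP$-probability that the first wide piece starts at
height at most $(b-1)n$. On that event the walk reaches $\{\psi>y\}$ within
$\{0\le h\le bn\}$, so $\vartheta\le\Theta_\psi(bn,y)/p\le1/4$. Summing over the index of
the first wide piece and using Markov's inequality,
\[
\vartheta\ge w\sum_{i=0}^{n-1}\Big(\hP\big(W_1+\dots+W_i\le(b-1)n\big)-\vartheta\Big)
\ge wn/4.\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:radius}
The radius $R=\max_{t\le\tau_1}\|X_t\|$ satisfies $\hE R<\infty$.
\end{proposition}

\begin{proof}
For $K\ge1$ consider the cone $\Gamma=\{x\ne0:\|x\|\le Kh(x)\}$, and put
\[
\zeta=\inf\{t\ge1:X_t-X_0\notin\Gamma\},\qquad H=\sup_{t<\zeta}h(X_t-X_0).
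\]
Note that $\zeta\le D$, and that $H=\infty$ a.s.\ on $\{\zeta=\infty\}$. We first show
that, if $n\ge2$ and $P_0(H>n)>0$,
\begin{equation}\label{eq:square}
\Theta_{\|\cdot\|}(n,10Kn)\le2d\,\varepsilon(n)^2,\qquad\text{where }
\varepsilon(n)=\frac{E_0[H+2;\,H\le n]}{n\,P_0(H>n)} .
\end{equation}

Fix a unit vector $e\in\Z^d$ and let $u(x)=e\cdot x+Kh(x)$. On $\Gamma$ we have
$0\le u\le2Kh$, and a step changes $u$ by at most $2K$. Start an attempt at time $0$
and end it at time $\zeta$. Start the next attempt at the first strict record of $u$
from then on, end it when the walk leaves the translated cone, and so on. Each
attempt departs only from sites unvisited before it began. Hence the heights
$H_1,H_2,\dots$ of the attempts are independent copies of $H$. (If there is a last
attempt, complete the sequence with independent copies.)

Let $N$ be the first index with $H_N>n$, and let $\Sigma=\sum_{i<N}(H_i+2)$. From the
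start of attempt $i$ to the start of the next one, the running maximum of $u$
grows by at most $2K(H_i+2)$. As long as the walk stays in $\{0\le h\le n\}$, attempt
$N$ cannot end and raises $u$ by at most $2Kn$. Until the walk leaves this slab we
therefore have
\[
e\cdot X_t\le u(X_t)\le2K(n+\Sigma).
\]
The mean of $\Sigma$ is $n\varepsilon(n)$, so $\Sigma>n$ with probability at most
$\varepsilon(n)$. When its partial sums first exceed $n$ they are at most $3n$, and the
remainder is a fresh copy of $\Sigma$. Thus $\Sigma>4n$ with probability at most
$\varepsilon(n)^2$, which proves \eqref{eq:square}.

Now suppose that $I(s)=\hE[R\wedge s]$ tends to infinity. The function $I$ is concave
and $I(s)=o(s)$. Fix a large $\alpha$, put $K=\alpha I(s)$, and let $s\to\infty$; the
constants $C$ below do not depend on $\alpha$. Let $n_0$ and $n_1$ be the smallest
powers of $2$ such that $I(20bKn_0)\ge I(s)/4$ and $Kn_1\ge s$. Then $n_0\to\infty$,
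and for large $s$,
\begin{equation}\label{eq:n0n1}
n_0\le n_1\le2s/K,\qquad I(40bKn_1)-I(20bKn_0)\ge I(s)/2 .
\end{equation}

Under $\hP$ the first piece has positive height at all positive times, so it
leaves $\Gamma$ with probability $o(1)$. Suppose that $H\le bn_1$ and that $\zeta$ falls
in the $m$-th piece, $m\ge2$. Then $m\le bn_1+1$, and the radii of the pieces satisfy
$R_1+\dots+R_m>K(m-1)\ge Km/2$. Truncating the radii at $s$ and applying the maximal
ergodic inequality gives
\[
\hP(H\le bn_1)\le o(1)+(bn_1+1)\frac{I(s)}{s}+\frac{2I(s)}{K}
\le\frac C\alpha+o(1).
\]
In particular $P_0(H>bn_1)\ge p/2$. Moreover $P_0(H\ge\sqrt{n_0},\,D<\infty)=o(1)$,
because $H\le\max_{t<D}h(X_t)$. With sums running over the powers of $2$ in
$[n_0,n_1]$, we get
\[
\sum_n\varepsilon(bn)
\le\frac4p\,E_0\Big[\frac{H+2}{\max(H,bn_0)};\,H\le bn_1\Big]
\le\frac C\alpha+o(1).
\]
For large $\alpha$, Lemma \ref{lem:transfer} and \eqref{eq:square} now give
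\[
\hP(R>20bKn)\le\hP(W>n)+C\varepsilon(bn)^2/n
\]
for these $n$. Since $\hE W<\infty$, we have $\sum_nn\hP(W>n)=o(1)$. Using
$I(2y)-I(y)\le y\hP(R>y)$ and \eqref{eq:n0n1},
\[
\frac{I(s)}2\le CK\big(\alpha^{-2}+o(1)\big)=I(s)\Big(\frac C\alpha+o(1)\Big).
\]
This is absurd if $\alpha$ is large.
\end{proof}

On $A_\ell$, the law of large numbers gives $X_{\tau_m}/m\to v:=\hE X_{\tau_1}$, where
$h(v)\ge1$. Also $R_m/m\to0$ by Proposition \ref{pr:radius}. Hence
$A_\ell\subset B_\nu$ a.s., with $\nu=v/|v|$. The reverse inclusion holds because
$\nu\cdot\ell>0$. This proves the first assertion, and that i) implies ii).

Assume ii). Clearly $P_0(A_{\ell'})=1$ if $\ell'\cdot\nu>0$. If $P_0(A_{\ell'})>0$, the
direction that the first assertion associates with $\ell'$ must be $\nu$, so
$\ell'\cdot\nu>0$. This is iii), which contains i). \qed

\subsection*{Proof of Theorem \ref{th:T}}
From now on $d=2$ and $\mu$ is strictly elliptic. By the zero-one law of \cite{ZM}
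and Theorem \ref{th:dir}, $P_0(B_\nu)=1$ for some $\nu$. After a lattice symmetry we
may assume $\nu_1>0$. We use the renewal structure in the direction $e_1$. Its ladder
times are the hitting times $T_k$ of the \emph{levels} $\{x_1=k\}$. Define
\[
\phi(x)=x_2-\frac{\nu_2}{\nu_1}x_1,\qquad Y=\phi(X_{\tau_1}),\qquad
\rho=\max_{t\le\tau_1}|\phi(X_t)| .
\]
We picture heights as vertical and the lateral coordinate $\phi$ as horizontal. We
know that $\hE\rho<\infty$ and $\hE Y=0$. The step sequences $(e_1)$ and
$(e_1,e_2,e_1)$ are both possible pieces, so $Y$ is not a.s.\ zero.

We begin by showing that long lateral crossings of a slab are unlikely.

\begin{lemma}\label{lem:barrier}
Let $h,\psi$ be linearly independent linear forms on $\R^2$. Let $n,y>0$ be such that
every translate of $\{0\le h\le n,\ 0\le\psi\le y\}$ contains a site, and assume
\[
P_0\big(X\text{ reaches }\{h\ge3n\}\text{ without leaving }\{|\psi|\le y\}\big)\ge a>0 .
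\]
There is $c>0$, depending only on $a$, with the following property. For every slab
$\mathcal S=\{r\le h\le r+n\}$ and every integer $k\ge1$, with $\PP$-probability at least
$1-2e^{-ck}$, all sites $x\in\mathcal S$ with $|\psi(x)|\le ky$ satisfy
\[
P_{x,\omega}\big(X\text{ reaches }\{|\psi|>5ky\}\text{ without leaving }\mathcal S\big)
\le2e^{-ck}.
\]
The conclusion also holds with a constant added to $\psi$.
\end{lemma}

\begin{proof}
Choose sites $z_1,\dots,z_k$ with $h(z_i)\in[r-n,r]$ such that the strips
$\{|\psi-\psi(z_i)|\le y\}$ are disjoint and contained in $\{ky<\psi<5ky\}$. Let $u_i(x)$
be the quenched probability, from $x$, of reaching $\{h\ge h(z_i)+3n\}$ without
leaving the $i$-th strip. A \emph{barrier} is a lattice path in this strip, from $z_i$
to $\{h\ge h(z_i)+3n\}$, along which $u_i\ge a/2$.

By the strong Markov property, the walk from $z_i$ has probability at most $a/2$ of
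visiting $\{u_i<a/2\}$ and then reaching its target within the strip. It therefore
traces a barrier with annealed probability at least $a/2$. So each strip contains
a barrier with $\PP$-probability at least $a/2$, independently of the others. With
probability at least $1-e^{-ck}$, at least $ak/4$ strips contain one.

By planarity, a walk that crosses such a strip within $\mathcal S$ visits a site of
its barrier. From there it has probability at least $a/2$ of leaving $\mathcal S$
before it leaves the strip. Hence it crosses all the strips with probability at
most $(1-a/2)^{ak/4}$. The other side is treated in the same way.
\end{proof}

Put $V(y)=\hE[Y^2;\rho\le y]$ and $g(y)=\hE[\rho;\rho>y]$. The next lemma is a
Lindeberg condition for the pieces.

\begin{lemma}\label{lem:lindeberg}
We have $y\,g(y)/V(y)\to0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Let $y_0$ be large and $g_0=g(y_0)$; we may assume $g_0>0$. Below, $o(1)$ refers to
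$y_0\to\infty$ and is uniform in $y\ge y_0$. For $y\ge y_0$ set
\[
\chi(y)=\frac{V(y)}y+y\,\hP(\rho>y)+y\,\hE\big[1\wedge(g_0W/y)^2\big],
\qquad G=\{\rho\le y,\ g_0W\le y\}.
\]
Then $\chi\le C$ and $\hP(G^c)\le\chi(y)/y$. Let $m=\hE[Y;G]/\hE[W;G]$ and
$\psi(x)=\phi(x)-mx_1$. Since $\hE Y=0$,
\[
|\hE[Y;G]|\le g(y)+y\hP(g_0W>y)\le Cg_0,
\]
so $|m|\le Cg_0$. On $G$ we thus have $R_{|\psi|}\le Cy$. The variable
$(Y-mW)\mathbf 1_G$ is centred and has variance at most $Cy\chi(y)$.

Take $n=\lfloor c_1y/\chi(y)\rfloor$ with $c_1$ a small constant, and note that
$n\ge cy$. Apply a union bound and Kolmogorov's inequality to the first
$\lceil3bn\rceil$ pieces. With $\hP$-probability at least $1/2$, the walk reaches
$\{x_1\ge3bn\}$ without leaving $\{|\psi|\le C_1y\}$. Lemma \ref{lem:barrier}, with
$a=p/2$, gives $\Theta_{|\psi|}(bn,5kC_1y)\le4e^{-ck}$. For large $k$ we can apply Lemma
\ref{lem:transfer}. Since $\rho\le R_{|\psi|}+|m|W$, we obtain, with $\lambda=C_2k$,
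\begin{align*}
\hP(\rho>\lambda y)&\le\hP(W>n)+\frac{Ce^{-ck}}n+\hP(g_0W>y)\\
&\le\big(Ce^{-ck}+o(1)\big)\frac{\chi(y)}y+\hP(g_0W>y).
\end{align*}

We integrate this over $y\ge y_0$. The integral of the left side is at least
$g(2\lambda y_0)/(2\lambda)$. By Fubini's theorem,
\[
\int_{y_0}^\infty\frac{\chi(y)}y\,dy\le\frac{V(y_0)}{y_0}+Cg_0,\qquad
\int_{y_0}^\infty\hP(g_0W>y)\,dy=o(1)\,g_0 .
\]
As $V$ is nondecreasing, the ratio $r(y)=yg(y)/V(y)$ satisfies
\[
r(2\lambda y_0)\le4\lambda^2\big(Ce^{-ck}+o(1)\big)\big(1+r(y_0)\big).
\]
The function $r$ is locally bounded for large $y$. If $\eta=4C\lambda^2e^{-ck}<1$,
iteration gives $\limsup r\le\eta/(1-\eta)$. Let $k\to\infty$.
\end{proof}

By Lemma \ref{lem:lindeberg}, $y^2\hP(\rho>y)=o(V(y))$. Hence $V$ is slowly varying,
$V(y)\sim\hE[Y^2;|Y|\le y]$, and $Y$ is in the domain of attraction of the normal law.
Choose $\sigma_n$, regularly varying of index $1/2$, such that
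$nV(\sigma_n)\sim\sigma_n^2\,\hE W$. Let $Z^n$ be the piecewise linear function with
$Z^n(k/n)=\phi(X_{T_k})/\sigma_n$.

For every $\varepsilon>0$, both $n\hP(\rho>\varepsilon\sigma_n)$ and $n\hP(W>\varepsilon n)$
tend to zero. Thus, among the first $O(n)$ pieces, the largest diameter after the
rescaling $x\mapsto(x_1/n,\phi(x)/\sigma_n)$ tends to zero in probability. The
functional central limit theorem for the $Y$'s and the law of large numbers for
the $W$'s give the following, under both $\hP$ and $P_0$.
\begin{itemize}
\item[(IP)] $Z^n$ converges in law, locally uniformly, to a standard Brownian motion
$B$. Up to any fixed height, the rescaled trajectory follows the graph of $Z^n$
within a distance that tends to zero in probability.
\end{itemize}

To obtain a quenched statement, consider two walks $X,X'$ that are independent
given $\omega$. Write $P_{x,x'}$ for their annealed law when they start at sites $x,x'$
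of level $0$. Let $E_m$ be the event that each stays strictly above level $0$ from
time $1$ until it reaches level $m$. Say that they are \emph{$y$-separated at level
$m$} if their first sites on that level are at distance at least $y$. Put
\[
\beta(m)=\inf_{x,x'}P_{x,x'}\big(E_m,\ \text{the walks are $\sigma_m$-separated at level }m\big).
\]

\begin{lemma}\label{lem:separate}
There are integers $K,m_0\ge2$ such that $\inf_{j\ge0}\beta(K^jm_0)>0$.
\end{lemma}

\begin{proof}
Let $v(x)=P_{x,\omega}(D=\infty)$. By ergodicity under lateral shifts, a.s.\ some site of
level $1$ has $v>0$. By strict ellipticity, $v(0)>0$ a.s. Choosing $\delta>0$ with
$\PP(v(0)\ge\delta)\ge3/4$, we get $P_{x,x'}(E_m)\ge c_0:=\delta^2/2$ for all $x,x',m$.
Strict ellipticity also gives $\beta(m)>0$ for each $m\ge2$: let both walks step up,
move apart along level $1$, and then go straight up.

Let $K$ be even. For $1\le i\le K/2$, let $F_i$ be the event that $E_{im}$ holds and that
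$im$ is the first of the levels $m,2m,\dots$ at which the walks are
$\sigma_m$-separated. Put $f=\sum_iP_{x,x'}(F_i)$. Restarting both walks at level
$(i-1)m$ gives $P_{x,x'}(F_i)\ge(c_0-f)\beta(m)$. Hence
\[
f\ge\min\big(c_0/2,\ c_0K\beta(m)/4\big).
\]

On $F_i$, restart again at level $im$. We ask that the two walks stay above this
level, follow disjoint paths up to level $Km$, and be $2\sqrt K\sigma_m$-separated
there. Since the paths are disjoint, we may compute with independent annealed
walks. By the reflection principle, the difference of two independent Brownian
motions stays above $-1/2$ for a time $K-i\in[K/2,K]$ and ends above $2\sqrt K$ with
probability at least $c/\sqrt K$. By (IP) under $\hP$, our request is therefore met
with probability at least $c_1/\sqrt K$ once $m\ge m_0(K)$. Here $c_1$ does not depend
on $K$, and the bound is uniform over initial distances at least $\sigma_m$.

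We may also assume $\sigma_{Km}\le2\sqrt K\sigma_m$ for $m\ge m_0(K)$. Thus
$\beta(Km)\ge c_1K^{-1/2}\inf_{x,x'} f$. For a large fixed $K$ this gives
$\beta(Km)\ge\min(c_2,2\beta(m))$ with $c_2>0$, and the lemma follows.
\end{proof}

\begin{proposition}\label{pr:quenched}
For every bounded continuous function $F$ on $C[0,\infty)$,
$E_{0,\omega}F(Z^n)\to EF(B)$ in $\PP$-probability.
\end{proposition}

\begin{proof}
By a variance computation, it suffices to show that under $P_{0,0}$ the pair
$(Z^n,Z'^n)$ converges in law to two independent Brownian motions. The pair is tight.
Let $(B,B')$ be a subsequential limit, $(\mathcal F_t)$ its filtration, and
$\Delta=B-B'$. Refining the subsequence, we may assume that $K^{j(n)}m_0/n\to s_0>0$
for suitable $j(n)\to\infty$. Let $\mathcal G_k$ be generated by the environment
strictly below level $k$ and by both paths up to their hitting times of level $k$.
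We take $k=\lfloor nt\rfloor$.

\emph{Both coordinates are martingales.} Let $\tau$ be the first renewal time of $X$
with $\tau\ge T_k$. Decomposing as in Lemma \ref{lem:renewal}, the translated path
after $\tau$ has law $\hP$ and is independent of $\mathcal G_k$. The path between $T_k$
and $\tau$ lies within one piece and is negligible. So the conditional law, given
$\mathcal G_k$, of the increments of $Z^n$ after $t$ converges in probability to
Wiener measure. The same holds for $Z'^n$. Hence $B$ and $B'$ are
$(\mathcal F_t)$-Brownian motions.

\emph{No time is spent on the diagonal.} Let $s=s_0K^{-i}$ with $i\ge0$. Restart both
walks at level $k$ and apply Lemma \ref{lem:separate} with $m=K^{j(n)-i}m_0$. In the
limit, $P(|\Delta_{t+s}|\ge\sqrt s\mid\mathcal F_t)\ge c$, with $c$ independent of $i$ and
$t$. Since $|\Delta|$ is a submartingale,
\[
E|\Delta_{t+s}|-E|\Delta_t|\ge c\sqrt s\,P(\Delta_t=0).
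\]
Integrating over $t\in[0,t_0]$ gives
$c\sqrt s\int_0^{t_0}P(\Delta_t=0)\,dt\le2s\sqrt{t_0+s}$. Letting $i\to\infty$, we find that
$P(\Delta_t=0)=0$ for almost every $t$.

\emph{There is no correlation off the diagonal.} Fix $\varepsilon>0$. After each walk
hits level $k$, stop it when $\phi$ has changed by more than $\varepsilon\sigma_n$. If the
walks are $3\varepsilon\sigma_n$-separated at level $k$, the stopped walks use disjoint
strips, so they are independent given $\mathcal G_k$. In the limit, on
$\{|\Delta_t|>3\varepsilon\}$, the increments of $B$ and $B'$ after $t$, each stopped on
leaving $(-\varepsilon,\varepsilon)$, are independent given $\mathcal F_t$. Over a time $s$,
stopping changes a Brownian increment by $o(\sqrt s)$ in $L^2$. Therefore
\[
\big|E[(B_{t+s}-B_t)(B'_{t+s}-B'_t)\mid\mathcal F_t]\big|
\le o(s)+s\mathbf 1_{\{|\Delta_t|\le3\varepsilon\}},
\]
where $o(s)$ is deterministic and uniform in $t$. Summing over finer and finer
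partitions of $[t,t']$,
\[
E\big|E[B_{t'}B'_{t'}-B_tB'_t\mid\mathcal F_t]\big|
\le\int_t^{t'}P(|\Delta_r|\le4\varepsilon)\,dr .
\]
The right side tends to zero with $\varepsilon$. So $BB'$ is a martingale, and L\'evy's
characterization shows that $B$ and $B'$ are independent.
\end{proof}

Now fix $\ell$ with $\ell\cdot\nu>0$. After multiplying $\ell$ by a positive constant,
$h(x)=x\cdot\ell$ is the sum of $x_1$ and a multiple of $\phi(x)$. From here on we
identify a site $x$ with the point
\[
\big(h(x)/n,\ \phi(x)/\sigma_n\big),
\]
whose coordinates we call its height and its lateral position. Since
$\sigma_n/n\to0$, this rescaling differs from the previous one by $o(1)$ on bounded
sets. So (IP) and Proposition \ref{pr:quenched} apply to it.

Proposition \ref{pr:quenched} concerns one starting site and has no rate of
convergence. Nevertheless, it extends to all sites simultaneously. Let $Q$ be an
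open rectangle with sides parallel to the axes, and let $J$ be a closed interval in
the interior of its top side. Let $u_n(x)$ be the quenched probability that the walk
from $x$ leaves $Q$ at the top, with lateral position in $J$. Let $U(x)$ be the same
probability for the graph of a Brownian motion started at $x$. The function $U$ is
continuous on $Q$.

\begin{proposition}\label{pr:uniform}
For every compact $\mathcal K\subset Q$, the maximum of $|u_n(x)-U(x)|$ over the sites
$x\in\mathcal K$ tends to zero in $\PP$-probability. The convergence is uniform over
translations of $(Q,J,\mathcal K)$.
\end{proposition}

\begin{proof}
Distances are taken in the sup norm. Fix $\eta>0$. Choose $\varepsilon\in(0,1)$ such that
the closed ball of radius $10\varepsilon$ around any point of $\mathcal K$ lies in $Q$, and
$U$ varies by at most $\eta$ on it. Choose $\Lambda\ge1$ such that the events
\[
O_r=\Big\{\max_{t\le4r}|B_t|<\Lambda\sqrt r/4\Big\},
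\]
whose probability does not depend on $r$, have probability greater than $1-\eta$. Take
$r_1>0$ with $\max(r_1,\Lambda\sqrt{r_1})<\varepsilon/2$, and let
$\mathcal R=\{4^{-i}r_1:0\le i\le i_0\}$. Let $O$ be the event that $O_{r_1}$ holds and that,
for some $r\in\mathcal R$, $B$ takes values above $2\Lambda\sqrt r$ and below
$-2\Lambda\sqrt r$ during $(r/4,3r/4)$. By scaling and Blumenthal's zero-one law, $O$ has
probability greater than $1-\eta$ if $i_0$ is large. All these events are open in path
space.

Put $\delta=4^{-i_0}r_1/100$. For large $n$, choose a $\delta$-net of the
$3\varepsilon$-neighbourhood of $\mathcal K$ consisting of a bounded number of sites. By
Proposition \ref{pr:quenched}, (IP) and translation invariance, the following holds
with $\PP$-probability tending to one for all sites $z$ of the net.
\begin{itemize}
\item $|u_n(z)-U(z)|\le\eta$.
\item For each of the events $O$ and $O_r$, $r\in\mathcal R$, with quenched probability at
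least $1-2\eta$, the displacement of the walk from $z$ follows within distance $\delta$
the graph of a function in that event, up to height $4r_1$.
\end{itemize}
Fix such an environment and a site $x\in\mathcal K$. The function $u_n$ is harmonic in $Q$
for the quenched walk. By the maximum principle there is a lattice path from $x$ to
the outside of $Q$ along which $u_n\ge u_n(x)$. Let $\Gamma$ be this path, stopped when it
reaches distance $\varepsilon$ from $x$. We look for a site of the net from which the walk
is likely to hit $\Gamma$.

Take a lowest point of $\Gamma$ as the origin. One of the two parts of $\Gamma$ issued
from it reaches distance $\varepsilon/2$. Follow this part as a continuous curve. At each
moment let $r$ be the smallest element of $\mathcal R$ that is at least the greatest
height reached so far. Stop when the height reaches $r_1$ or the lateral position
reaches $\pm\Lambda\sqrt r$. One of the two must happen.

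In the first case, $\Gamma$ crosses each rectangle
$[0,r]\times[-\Lambda\sqrt r,\Lambda\sqrt r]$, $r\in\mathcal R$, from bottom to top. Let $z$ be
a site of the net within $\delta$ of the origin. A walk from $z$ that follows $O$ crosses
one of these rectangles from side to side.

In the second case, $\Gamma$ crosses $[0,r]\times[0,\Lambda\sqrt r]$ from side to side, up to
reflection. Let $z$ be a site of the net within $\delta$ of $(-r,\Lambda\sqrt r/2)$. A walk
from $z$ that follows $O_r$ crosses this rectangle from bottom to top.

In both cases the walk from $z$ hits $\Gamma$ before leaving $Q$ with probability at least
$1-2\eta$. So $u_n(z)\ge(1-2\eta)u_n(x)$, and $u_n(x)\le U(x)+4\eta$. The same argument
applied to $1-u_n$ gives $u_n(x)\ge U(x)-4\eta$. None of the estimates depends on the
position of $Q$.
\end{proof}

For $(i,j)\in\Z^2$, the \emph{cell} $(i,j)$ is the set of sites in
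$[i-\frac12,i+\frac12)\times[j-\frac12,j+\frac12)$. We say that it lies in row $i$. For a
site $x$ in row $i$ and an integer $L\ge1$, define the odds
\[
q_L(x)=\frac{P_{x,\omega}(X\text{ reaches height}\le i-L\text{ before height}\ge i+L)}
{P_{x,\omega}(X\text{ reaches height}\ge i+L\text{ before height}\le i-L)} .
\]
By transience the two probabilities add up to one. They depend only on the
environment at heights in $(i-L,i+L)$. For a cell $\mathsf c$, let $q_L(\mathsf c)$ be the
maximum of $q_L$ on $\mathsf c$. Proposition \ref{pr:uniform}, applied to wide rectangles,
shows that
\begin{equation}\label{eq:seed}
\sup_{\mathsf c}\PP\big(q_1(\mathsf c)>e^{-2}\big)\longrightarrow0\qquad(n\to\infty).
\end{equation}
The next lemma is our substitute for uniform ellipticity.

\begin{lemma}\label{lem:perc}
There is $\kappa\in(0,1)$ such that, for every $A>0$ and all large $n$,
\[
\PP\big(q_L(\mathsf c)>\kappa^{-2L}\big)\le e^{-AL}
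\qquad\text{for all cells $\mathsf c$ and all }L\ge1 .
\]
\end{lemma}

\begin{proof}
Call the cell $(i,j)$ \emph{open} if, from each of its sites and for each
$j'\in\{j-1,j,j+1\}$, the walk has probability at least $\kappa$ of leaving
$(i-1,i+1)\times(j-2,j+2)$ at a site of the cell $(i+1,j')$. By Proposition
\ref{pr:uniform}, we can fix $\kappa$ so that each cell is closed with probability at most
$\pi_n$, where $\pi_n\to0$. Cells whose indices are congruent modulo $4$ have independent
states.

Say $\mathsf c=(0,0)$. A cell in a row $i\le L$ is \emph{blocked} if no sequence of open
cells leads from it to row $L$ by steps $(1,-1)$, $(1,0)$, $(1,1)$. Cells above row $L$ are
not blocked. Thus a blocked cell is either closed or has its three upper neighbours
blocked. From an unblocked cell in a row $i\in(-L,L)$, the walk reaches height $\ge L$
before height $\le-L$ with probability at least $\kappa^{2L}$.

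Let $\mathcal C$ be the cluster of blocked cells containing $(0,0)$, with diagonal
neighbours allowed; it may be empty. By strict ellipticity the walk leaves every
finite set. Hence $q_L(\mathsf c)\le\kappa^{-2L}$ unless $\mathcal C$ contains a cell at distance
$L-1$ from $(0,0)$. This last event depends on finitely many cells. Declaring all other
cells open, we may assume that $\mathcal C$ is finite.

View $\mathcal C$ as a union of unit squares. Its outer boundary is a connected set of
$m\ge2L$ unit edges surrounding the origin. Let $N$ be the number of closed cells of
$\mathcal C$ adjacent to these edges. Each top edge belongs to a closed cell, and there are
as many bottom edges as top edges. Suppose that a side edge separates an open cell
$(i,j)\in\mathcal C$ from the exterior cell $(i,j\pm1)$. Then $(i+1,j\pm1)\in\mathcal C$, and
the bottom edge of this cell is on the outer boundary. So there are at most $2N+2N$
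side edges, and $m\le6N$.

There are at most $C^m$ choices for the boundary and its closed cells. At least $N/16$ of
these cells have independent states. The probability to be bounded is thus at most
$\sum_{m\ge2L}(C\pi_n^{1/96})^m$, which is at most $e^{-AL}$ for large $n$.
\end{proof}

We also need Lemma \ref{lem:barrier} in the present units. For large $n$, regular
variation gives $\sigma_{Ln}\le2L\sigma_n$ for all $L\ge1$. By (IP) at scale $Ln$, the lemma
applies to $h$ and $\phi$ with slab width $2Ln$, $y=L\sigma_n$, and an absolute constant
$a$. Taking $k=L^2$, we get an absolute constant $c_*>0$ such that the following holds
for all large $n$, all $L\ge1$ and every cell, which we take as the origin.
\begin{itemize}
\item[(LB)] With $\PP$-probability at least $1-2e^{-c_*L^2}$, from every site of the cell,
the quenched probability that the lateral position leaves $[-5L^3,5L^3]$ while the
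height stays in $[-L,L]$ is at most $2e^{-c_*L^2}$.
\end{itemize}

Fix $\gamma\in(0,1)$. For a large integer $M$, put $C_0=17+16\log(1/\kappa)$ and
\begin{gather*}
L_0=1,\qquad M_k=M^{k+1},\qquad L_{k+1}=M_kL_k,\qquad N_k=22M_kL_{k+1}^3,\\
\lambda_0=2,\qquad\lambda_{k+1}=\lambda_k-C_0M_k^{\gamma-1}.
\end{gather*}
Note that $M\le L_{k+1}\le ML_k^2$ and $\log L_{k+1}/\log L_k\to1$. We fix $M\ge4$ so large
that, for all $k\ge0$,
\begin{equation}\label{eq:M}
\begin{gathered}
\lambda_k\ge1,\qquad\log(4M_k)\le M_k^\gamma,\qquad N_k\le e^{ML_k^\gamma/2},\\
6e^{-c_*L_{k+1}^2}\le\min\big(e^{-2L_{k+1}},\,e^{-ML_{k+1}^\gamma}\big).
\end{gathered}
\end{equation}
Since $L_{k+1}^\gamma/L_k$ is bounded, we can then fix $A$ such that
\begin{equation}\label{eq:A}
3N_ke^{-AL_k}\le e^{-ML_{k+1}^\gamma}\qquad\text{for all }k\ge0 .
\end{equation}
Finally we fix $n$ so large that Lemma \ref{lem:perc} and (LB) hold and the probability
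in \eqref{eq:seed} is at most $e^{-M}$. Call a cell \emph{$k$-good} if
$q_{L_k}(\mathsf c)\le e^{-\lambda_kL_k}$.

\begin{proposition}\label{pr:renorm}
For every $k\ge0$, each cell is $k$-good with probability at least $1-e^{-ML_k^\gamma}$.
\end{proposition}

\begin{proof}
The case $k=0$ holds by the choice of $n$. Assume the statement for $k$, and take the
given cell as the origin. For $|i|<M_k$, let \emph{line} $i$ consist of the cells
$(iL_k,j)$ with $|j|\le5L_{k+1}^3$. The lines contain at most $N_k$ cells in all. Call a
line bad if one of its cells is not $k$-good. Consider three events.
\begin{itemize}
\item[(a)] At most $8M_k^\gamma$ lines are bad.
\item[(b)] Every cell of every line has $q_{L_k}\le\kappa^{-2L_k}$.
\item[(c)] The event in (LB) holds for $L=L_{k+1}$.
\end{itemize}
Lines whose indices have the same parity depend on disjoint slabs. By \eqref{eq:M},
(a) therefore fails with probability at most
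\[
2\big(N_ke^{-ML_k^\gamma}\big)^{4M_k^\gamma}\le2e^{-2ML_{k+1}^\gamma}
\le\tfrac13e^{-ML_{k+1}^\gamma}.
\]
The same final bound holds for (b), by Lemma \ref{lem:perc} and \eqref{eq:A}, and for (c),
by \eqref{eq:M}. It remains to check that (a), (b) and (c) make the cell $(k+1)$-good.

Start the walk in the cell, and give it the index $0$. When its index is $i$, wait until
it reaches height $\ge(i+1)L_k$ or height $\le(i-1)L_k$, and change the index to $i+1$ or
$i-1$ accordingly. If such a move starts in line $i$, the odds of going down are at most
$r_i$, where $r_i=\kappa^{-2L_k}$ for a bad line and $r_i=e^{-\lambda_kL_k}$ otherwise. Put
\[
f(i)=\sum_{j=i}^{M_k-1}\ \prod_{l=-M_k+1}^{j}r_l,\qquad|i|\le M_k,
\]
with the usual conventions for empty sums and products. Then $f$ of the index is a
nonnegative supermartingale, if we stop it at $\pm M_k$ and set it to zero as soon as a
move starts outside the lines. We have $f(-M_k)\ge1$, and each product in $f(0)$ has at
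least $M_k$ factors. By (a) and (c), the probability of reaching the index $-M_k$ before
$M_k$ is thus at most
\[
M_k\,e^{-\lambda_kL_k(M_k-8M_k^\gamma)}\,\kappa^{-16L_kM_k^\gamma}+2e^{-c_*L_{k+1}^2}.
\]
By \eqref{eq:M} and $\lambda_k\le2$, this is at most
\[
\tfrac12\exp\big(-\lambda_kL_{k+1}+C_0L_kM_k^\gamma\big)
=\tfrac12e^{-\lambda_{k+1}L_{k+1}}.
\]
So the odds are at most $e^{-\lambda_{k+1}L_{k+1}}$.
\end{proof}

We can now conclude. Let $\mathcal D_k$ be the event that the index at scale $L_k$ of the
walk started at $0$ decreases at least once before it reaches $M_k$. By Proposition
\ref{pr:renorm}, (LB) and \eqref{eq:M}, for large $k$,
\[
P_0(\mathcal D_k)\le N_ke^{-ML_k^\gamma}+M_ke^{-L_k}+4e^{-c_*L_{k+1}^2}\le e^{-L_k^\gamma}.
\]
Suppose that no $\mathcal D_j$ with $j\ge k$ occurs. Then the height stays above $-L_k$ until
it reaches $L_{k+1}$. For each $j>k$, it stays positive between the times at which it
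reaches $L_j$ and $L_{j+1}$. Hence, for large $k$,
\[
P_0\Big(\inf_tX_t\cdot\ell\le-nL_k\Big)\le\sum_{j\ge k}e^{-L_j^\gamma}\le2e^{-L_k^\gamma}.
\]
Here $n$ is fixed and $\log L_{k+1}/\log L_k\to1$. The bound of Theorem \ref{th:T} follows
for every exponent smaller than $\gamma$. Since $\gamma\in(0,1)$ was arbitrary, the theorem
is proved. \qed

\begin{thebibliography}{99}

\bibitem{BDR} N.~Berger, A.~Drewitz and A.~F.~Ram\'{\i}rez,
Effective polynomial ballisticity conditions for random walk in random environment,
\emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{BZ} N.~Berger and O.~Zeitouni,
A quenched invariance principle for certain ballistic random walks in i.i.d.\
environments, in \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008.

\bibitem{BS} E.~Bolthausen and A.-S.~Sznitman,
On the static and dynamic points of view for certain random walks in random
environment, \emph{Methods Appl. Anal.} 9 (2002).

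\bibitem{BRS} \'E.~Bouchet, A.~F.~Ram\'{\i}rez and C.~Sabot,
Sharp ellipticity conditions for ballistic behavior of random walks in random
environment, \emph{Bernoulli} 22 (2016).

\bibitem{CR} D.~Campos and A.~F.~Ram\'{\i}rez,
Ellipticity criteria for ballistic behavior of random walks in random environment,
\emph{Probab. Theory Related Fields} 160 (2014).

\bibitem{DR} A.~Drewitz and A.~F.~Ram\'{\i}rez,
Asymptotic direction in random walks in random environment revisited,
\emph{Braz. J. Probab. Stat.} 24 (2010); arXiv:0902.1115.

\bibitem{GR} E.~Guerra and A.~F.~Ram\'{\i}rez,
A proof of Sznitman's conjecture about ballistic RWRE,
\emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{LG} \emph{Local geometry of large deviations near the origin of random walks
in random environment}, preprint, arXiv:2612.31284 (2026).

\bibitem{O1} OpenAI, \emph{Directional transience implies ballisticity},
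preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, \emph{A directional zero--one law under strict ellipticity},
preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{ST} C.~Sabot and L.~Tournier,
Reversed Dirichlet environment and directional transience of random walks in
Dirichlet environment, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 47 (2011).

\bibitem{Si} F.~Simenhaus,
Asymptotic direction for random walks in random environments,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 43 (2007), 751--761.

\bibitem{Sz} A.-S.~Sznitman,
An effective criterion for ballistic behavior of random walks in random environment,
\emph{Probab. Theory Related Fields} 122 (2002), 509--544.

\bibitem{SZ} A.-S.~Sznitman and M.~Zerner,
A law of large numbers for random walks in random environment,
\emph{Ann. Probab.} 27 (1999), 1851--1869.

\bibitem{ZM} M.~P.~W.~Zerner and F.~Merkl,
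A zero-one law for planar random walks in random environment,
\emph{Ann. Probab.} 29 (2001), 1716--1732.

\end{thebibliography}
\end{document}
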